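\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\nin}{\noindent}
\newcommand{\sub}{\subseteq}

\begin{document}

\title[Rigidity of colorings of $\Z^d$]{Note on the rigidity of colorings of $\Z^d$ with nearly linearly many colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the periodic maximal-entropy Gibbs measures for proper $q$-colorings of $\Z^d$ when
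\[d\ge Cq\log q.\]
There is exactly one extremal such measure for each way of dividing the colors, as equally as possible, between the even and odd vertices. Peled and Spinka proved this for $d\ge Cq^{10}\log^2q$ and left open the correct power of $q$; our result shows that it is $1$. The main step is a container lemma for colorings, in which all members of a container are compared with one reference coloring.
\end{abstract}

\maketitle

\section{Introduction}

All colorings in this note are proper and use colors from $[q]=\{1,\dots,q\}$. A probability measure on colorings of $\Z^d$ is \textit{Gibbs} if, given the colors outside any finite set, it is uniform on the possible completions. We call a Gibbs measure \textit{maximal} if it is invariant under a full-rank lattice of translations and its entropy per vertex has the largest possible value,
\[h=\lim_{m\to\infty}m^{-d}\log|\{\mbox{colorings of }\{1,\dots,m\}^d\}|.\]
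(Logarithms are natural.) Say $A\sub[q]$ is \textit{balanced} if $|A|\in\{\lfloor q/2\rfloor,\lceil q/2\rceil\}$. A vertex $v$ is an \textit{$A$-defect} of a coloring $\sigma$ if $v$ is even and $\sigma_v\notin A$, or $v$ is odd and $\sigma_v\in A$.

\begin{thm}\label{MT}
There is a constant $C$ such that the following hold whenever $q\ge3$ and $d\ge Cq\log q$.

\nin{\rm(a)} For each balanced $A$ there is a maximal measure $\mu_A$ with
\begin{equation}\label{eq.MT}
\mu_A(v\mbox{ is an $A$-defect})\le e^{-d/(200q)}\qquad\forall v\in\Z^d.
\end{equation}
The $\mu_A$'s are distinct, extremal, and invariant under all parity-preserving automorphisms of $\Z^d$.

\nin{\rm(b)} Every maximal measure is a convex combination of the $\mu_A$'s.
\end{thm}

\nin The Gibbs measure is unique when $q>4d$ (see \cite{SS}), so the assumption on $d$ is optimal up to the factor $C\log q$. The order $d/q$ of the exponent in \eqref{eq.MT} is also optimal (Remark \ref{rmk:sharp}).

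\bigskip

\nin\textit{Background.} Order of this kind was predicted for $q=3$ by Koteck\'y \cite{Kot}, and was established for $q=3$ and large $d$ by Peled \cite{Pel} and by Galvin, Kahn, Randall and Sorkin \cite{GKRS}. The case of general $q$, and the classification, are due to Peled and Spinka \cite{PS}:

\begin{thm}\label{thm:PS}
The conclusions of Theorem \ref{MT} hold for $d\ge Cq^{10}\log^2q$, with $\exp[-d/(q^3(q+\log d))]$ on the rhs of \eqref{eq.MT}.
\end{thm}

\nin To our knowledge this range has not been improved. Peled and Spinka point out that $d$ must be at least some power of $q$, and that the correct power is unknown \cite[Section 1.2]{PS}. Theorem \ref{MT} determines it for the classification above. We do not know whether the factor $\log q$ is needed, and we do not extend the results of \cite{PS} on finite domains with prescribed boundary patterns.

Our starting point is Park's proof \cite{Park} of an improved form of Sapozhenko's graph container lemma \cite{Sap}. Its idea (see also \cite{HK,KP}) is to select, at no cost, one of the objects assigned to a container, and to pay only for the differences between the other objects and this one. Lemma \ref{main lemma} applies this idea to the lists of colors seen by the vertices. The new point is that each difference can be charged $O(\log d/d)$, rather than a constant (see Remark \ref{rmk:imp}).

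For the hard-core model, Hadas and Peled \cite{HP} recently proved long-range order at fugacity $\Omega(\log d/d)$. We follow them in passing from an estimate on a torus to $\Z^d$ by reflection positivity. The use of chessboard estimates to control \textit{all} invariant Gibbs measures goes back to Biskup and Koteck\'y \cite{BK}.

\bigskip

\nin\textit{Definitions.} We work in $\Z^d$ or in the torus $\T=(\Z/2m\Z)^d$, which has $n=(2m)^d$ vertices; $m$ is always large in terms of $d$. The parity of a vertex is that of its coordinate sum. We write $N(U)$ for the set of vertices with a neighbor in $U$, and $N[U]=U\cup N(U)$. A set is \textit{$k$-linked} if it becomes connected when its vertices at distance at most $k$ are joined. The maximal $k$-linked subsets of a set are its \textit{$k$-components}, and $4$-components are called \textit{clusters}. A subset of $\Z^d$ is \textit{$*$-connected} if it is connected under $\ell^\infty$-adjacency.

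When $A$ is understood, $D(\sigma)$ is the set of $A$-defects of $\sigma$. With $\kappa=\lfloor q^2/4\rfloor$, exactly $\kappa^{n/2}$ colorings of $\T$ have no defects.

Let $P$ be the transition operator of simple random walk. We measure the boundary of a finite set $G$ by
\begin{equation}\label{energy}
\cE(G)=\langle\one_G,(I-P^2)\one_G\rangle=\frac1{8d^2}\sum_v\sum_{u,u'\in N(v)}(\one_G(u)-\one_G(u'))^2.
\end{equation}
In particular, at most $4d^2\cE(G)$ pairs of vertices at distance $2$ have exactly one member in $G$.

Taking $C$ large, we may assume that $d$ is larger, and $q\log d/d$ smaller, than any given positive constant. The constants in $O(\cdot)$ are absolute, while $o(\cdot)$ refers to $m\to\infty$ with everything else fixed. A sequence of events is \textit{negligible} if their probabilities for a uniform coloring of $\T$ are at most $e^{-an}$ for all large $m$, with $a>0$ independent of $m$. As in \cite{Park}, a choice among $M$ options has \textit{cost} $\log M$.

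\bigskip

\nin\textit{Outline.} Section \ref{sec:tools} collects preliminaries. Section \ref{sec:ml} contains the container lemma, which is used twice in Section \ref{sec:MT}: first to find the set $A$, and then to show that defects do not percolate.

\section{Tools}\label{sec:tools}

We begin with some standard counting estimates.

\begin{prop}\label{prop:count}
{\rm(a)} For $0<x\le M$, a set of size at most $M$ has at most $(eM/x)^x$ subsets of size at most $x$.

\nin{\rm(b)} In a graph of maximum degree at most $\Delta$, a given vertex lies in at most $(e\Delta)^j$ connected sets of size $j$.

\nin{\rm(c)} Given a finite vertex set $\Pi$, the cost of a set $T$ such that $|T|\le x$ and every $80$-component of $T\cup\Pi$ meets $\Pi$ is $O((x+|\Pi|)\log d)$.
\end{prop}

\nin Parts (a) and (b) are well known (see e.g.\ \cite[Section 2]{HK}). For (c), apply (b) with $\Delta=(2d+1)^{80}$: the sum of $(2e\Delta)^{-|T\cup\Pi|}$ over the possible sets $T\cup\Pi$ is at most $2^{|\Pi|}$, and there are at most $2^{|\Pi|}$ choices for $T\cap\Pi$.

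\begin{prop}\label{prop:walk}
For each fixed $r\ge1$, all vertices $u,u'$ and all finite $G$, we have $P^{2r}(u,u')\le(r/d)^r$ and
\[\|\one_G-P^{2r}\one_G\|_2^2\le\langle\one_G,(I-P^{2r})\one_G\rangle\le r\cE(G).\]
\end{prop}

\begin{proof}
The steps of a closed walk of length $2r$ can be matched in opposite pairs. With Cauchy--Schwarz this gives $P^{2r}(u,u')\le P^{2r}(u,u)\le(2r-1)!!\,(2d)^{-r}$. The second assertion holds because the spectrum of $P^2$ lies in $[0,1]$, where $(1-x^r)^2\le1-x^r\le r(1-x)$.
\end{proof}

From now on $\ell=2d^3$ and $R_x=x+\{1,\dots,\ell\}^d$.

\begin{prop}\label{prop:isop}
Let $f$ be a function on one parity class of $R_x$, and let $b$ be the number of pairs at distance $2$ in this class on which $f$ takes different values. Then $f$ is constant outside a set of at most $\ell b$ vertices.
\end{prop}

\begin{proof}
Cutting $R_x$ into dominoes in direction $e_1$ identifies the class with the grid $\Gamma=[\ell/2]\times[\ell]^{d-1}$, in such a way that grid neighbors are at distance $2$. Pass from one uniform point of $\Gamma$ to an independent one by changing the coordinates in turn. The $i$th move stays in a uniformly random line in direction $i$, and there are at least $|\Gamma|/\ell$ such lines. Since $f$ is nonconstant on at most $b$ lines in all, the two points have different values with probability at most $\ell b/|\Gamma|$. Now fix the best choice of the first point.
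\end{proof}

The uniform coloring of $\T$ is reflection positive for coordinate hyperplanes through vertices: given the colors of the vertices fixed by the reflection, the two halves are independent and identically distributed. So it satisfies the chessboard estimate.

\begin{prop}[\cite{FILS}; see \cite{Bis}, Section 5]\label{prop:chess}
Suppose $\ell$ divides $m$, and let $\mathbb L$ be a coset of $\ell\Z^d$ in $\T$. For $x\in\mathbb L$ let $E_x$ be an event determined by the colors on the block $x+\{0,\dots,\ell\}^d$, and assume that reflection in the common face of two neighboring blocks exchanges their events. Then for $K\sub\mathbb L$,
\[\PP\Big(\bigcap_{x\in K}E_x\Big)\le\PP\Big(\bigcap_{x\in\mathbb L}E_x\Big)^{|K|\ell^d/n}.\]
\end{prop}

\begin{prop}[\cite{Tim}]\label{prop:sep}
If $Z\sub\Z^d$ meets every nearest-neighbor path between two vertices $x,y\notin Z$, then so does some $*$-connected subset of $Z$.
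\end{prop}

Finally, we need to move a maximal measure $\mu$ to the torus. The hyperplanes $x_i\in\{0,m\}$ cut $\T$ into $2^d$ reflected copies of $\Lambda=\{0,\dots,m\}^d$, which overlap only in their boundaries. Color the boundary of $\Lambda$ according to $\mu$, use these colors on the boundary of every copy, and fill the copies independently according to the conditional law of $\mu$ on $\Lambda$. This gives a random coloring of $\T$, whose law we call $\mu^{(m)}$. Each copy is colored according to $\mu|_\Lambda$, and the reflections preserve parity.

\begin{lem}\label{lem:transfer}
If $\mu$ is maximal and $E=E_m$ is negligible, then $\mu^{(m)}(E)\to0$.
\end{lem}

\begin{proof}
The boundary of $\Lambda$ has entropy $o(n)$, so $H(\mu^{(m)})\ge hn-o(n)$. On the other hand, $\T$ has at most $e^{hn+o(n)}$ colorings, of which a fraction at most $e^{-an}$ lie in $E$. Hence $H(\mu^{(m)})\le\log2+hn+o(n)-an\,\mu^{(m)}(E)$.
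\end{proof}

\section{Main Lemma}\label{sec:ml}

Fix a balanced $A$, a set $S\sub\T$ and a parity class $Y$ of $\T$, and let $X$ be the other class. Put $L^0=A$ if $Y$ is odd and $L^0=[q]\setminus A$ if $Y$ is even. For a coloring $\sigma$ of $\T$ with $N[D(\sigma)]\sub S$, define the \textit{list} of $u\in Y$ by
\[L_u=\begin{cases}\sigma(N(u))&\mbox{if $u\in S$;}\\ L^0&\mbox{otherwise.}\end{cases}\]
In both cases,
\begin{equation}\label{lists}
\mbox{$L_u$ is determined by $\sigma|_X$,}\qquad\sigma(N(u))\sub L_u,\qquad\sigma_u\notin L_u.
\end{equation}
Let $F_c=\{u\in Y:c\in L_u\triangle L^0\}$ $(\sub S)$ and
\[\tau_Y(\sigma)=\sum_{c\in[q]}\cE(F_c)+\frac1q|\{u\in Y:L_u\mbox{ is not balanced}\}|.\]
Write $\cG(S,Y,t)$ for the set of colorings with $N[D(\sigma)]\sub S$ and $\tau_Y(\sigma)\ge t$.

\begin{lem}\label{main lemma}
If $t\ge\max\{d/50,\,|S|/d^{50}\}$, then
\[\log|\cG(S,Y,t)|\le\frac n2\log\kappa-\frac t{2q}.\]
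\end{lem}

\begin{remark}\label{rmk:imp}
In \cite{Park} the difference between a set and its reference is written out, at a cost proportional to the size $t$ of the boundary. We cannot afford this, since our saving is only $t/q$. Instead, the reference supplies a prior distribution for each list. The next inequality charges only a $1/d$ fraction of the resulting description length, while retaining the saving. It is a variant of the entropy bounds of Kahn \cite{Kahn} and Galvin and Tetali \cite{GT}, and its proof borrows the square-root likelihood ratio argument of Barron and Cover \cite{BC}.
\end{remark}

\begin{lem}\label{lem:entropy}
Let $\sigma$ be any random coloring of $\T$ with $N[D(\sigma)]\sub S$. For $u\in Y$, let $\pi_u$ be a fixed probability distribution on subsets of $[q]$ with $\pi_u(L_u)>0$ a.s. Then
\[H(\sigma)\le\E\Big[\frac n2\log\kappa-\frac{\tau_Y(\sigma)}q+\frac1d\sum_{u\in Y}\log\frac1{\pi_u(L_u)}\Big].\]
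\end{lem}

\begin{proof}
Order $X$, and for $v\in X$ let $p_v$ be the conditional law of $\sigma_v$ given the colors of the earlier vertices of $X$. Thus $H(\sigma|_X)=\sum_vH_v$, where $H_v=-\E\log p_v(\sigma_v)$. For nonempty $L\sub[q]$, let $\xi_L=\one_L/\sqrt{|L|}\in\mathbb R^q$ and $\beta_v(L)=\langle\sqrt{p_v},\xi_L\rangle$. For $u\in Y$ set
\[M_u(L)=\prod_{v\in N(u)}\frac{\xi_L(\sigma_v)}{\beta_v(L)\sqrt{p_v(\sigma_v)}},\]
where a factor with $\beta_v(L)=0$ is read as $0$.

Given the earlier colors, each factor has mean at most $1$. So $\E M_u(L)\le1$ for each fixed $L$, and
\[\E[\pi_u(L_u)M_u(L_u)]\le\sum_{L\neq\emptyset}\pi_u(L)\,\E M_u(L)\le1.\]
By \eqref{lists}, $M_u(L_u)>0$ a.s., and Jensen's inequality gives
\[\frac12\sum_{v\in N(u)}H_v\le\E\Big[d\log|L_u|+\log\frac1{\pi_u(L_u)}+\sum_{v\in N(u)}\log\beta_v(L_u)\Big].\]
Sum over $u$, divide by $d$, and add the bound $H(\sigma|_Y\mid\sigma|_X)\le\sum_u\E\log(q-|L_u|)$, which also follows from \eqref{lists}. The result is
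\begin{equation}\label{H}
\begin{split}
H(\sigma)\le\E\Big[\sum_{u\in Y}\log\big(|L_u|(q-|L_u|)\big)&+\frac1d\sum_{u\in Y}\log\frac1{\pi_u(L_u)}\\
&+\sum_{v\in X}\frac1d\sum_{u\in N(v)}\log\beta_v(L_u)\Big].
\end{split}
\end{equation}

Each term of the first sum is at most $\log\kappa$, and is at most $\log(\kappa-1)\le\log\kappa-q^{-2}$ if $L_u$ is not balanced. For the last sum, let $\bar\xi_v$ be the average of $\xi_{L_u}$ over $u\in N(v)$. Since $\sqrt{p_v}$ and the $\xi_L$'s are unit vectors,
\[
\begin{split}
\frac1d\sum_{u\in N(v)}\log\beta_v(L_u)&\le\log\langle\sqrt{p_v},\bar\xi_v\rangle^2\le\|\bar\xi_v\|_2^2-1\\
&=-\frac1{8d^2}\sum_{u,u'\in N(v)}\|\xi_{L_u}-\xi_{L_{u'}}\|_2^2.
\end{split}
\]
As $\|\xi_L-\xi_{L'}\|_2^2\ge|L\triangle L'|/q$, \eqref{energy} shows that the sum of this over $v\in X$ is at most $-q^{-1}\sum_c\cE(F_c)$. Inserting these bounds in \eqref{H} gives the lemma.
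\end{proof}

\begin{proof}[Proof of Lemma \ref{main lemma}]
We show that at most $\kappa^{n/2}e^{-3t/(4q)}$ members of $\cG(S,Y,t)$ have $\tau_Y(\sigma)<2t$. This suffices, since we may apply it to $t,2t,4t,\dots$ and $t/q$ is large.

\medskip

\nin\textit{Containers.} Let $p=d^{-53}$ and $r=105$. Given $\sigma$, form $W_c\sub F_c$ ($c\in[q]$) by keeping each element independently with probability $p$, and put $f_c=p^{-1}P^{2r}\one_{W_c}$. Then $\E\sum_c|W_c|\le pq|S|\le t/d^2$. Also $\E f_c=P^{2r}\one_{F_c}$, so by Proposition \ref{prop:walk},
\[
\begin{split}
\E\sum_c\|f_c-\one_{F_c}\|_2^2&\le\sum_c\Big[r\cE(F_c)+\frac1p\sum_{w\in F_c}\sum_uP^{2r}(u,w)^2\Big]\\
&\le2rt+p^{-1}q|S|(r/d)^r\le3rt.
\end{split}
\]
By Markov's inequality we may therefore assign to $\sigma$ a \textit{container} $W=(W_c)_c$ with
\begin{equation}\label{cont}
\sum_c|W_c|\le3t/d^2\qquad\mbox{and}\qquad\sum_c\|f_c-\one_{F_c}\|_2^2\le9rt.
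\end{equation}
We may view $W$ as a subset of $S\times[q]$, a set of size at most $d^{51}t$. So Proposition \ref{prop:count}(a) bounds the cost of $W$ by $O(t\log d/d^2)$.

\medskip

\nin\textit{The reference coloring.} Let $\cC\neq\emptyset$ be the set of colorings assigned to a given $W$. Choose any $\sigma^*\in\cC$, and denote its lists and sets by $L^*_u$ and $F_c^*$. The $f_c$'s depend only on $W$, so \eqref{cont} gives, for every $\sigma\in\cC$,
\[\sum_{u\in Y}|L_u\triangle L_u^*|=\sum_c\|\one_{F_c}-\one_{F^*_c}\|_2^2\le36rt.\]
With $z=d^{-51}$, let $\pi_u(L)=z^{|L\triangle L_u^*|}(1+z)^{-q}$ for $u\in Y\cap S$, and let $\pi_u$ be the point mass at $L^0$ for $u\in Y\setminus S$. Then every $\sigma\in\cC$ satisfies
\[\sum_{u\in Y}\log\frac1{\pi_u(L_u)}\le36rt\log\frac1z+zq|S|=O(t\log d).\]
Lemma \ref{lem:entropy}, applied to a uniform member of $\cC$, now yields
\[\log|\cC|\le\frac n2\log\kappa-\frac tq+O\Big(\frac{t\log d}d\Big).\]
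Since $q\log d/d$ is small, the error term and the cost of $W$ add up to at most $t/(4q)$.
\end{proof}

We next deduce a bound for clusters of defects. For a finite $\gamma\sub D(\sigma)$, put
\[G_c(\gamma)=N(\{v\in\gamma:\sigma_v=c\}),\quad g(\gamma)=\sum_c|G_c(\gamma)|,\quad t(\gamma)=\sum_c\cE(G_c(\gamma)).\]
Each $G_c(\gamma)$ lies in a single parity class. For a finite vertex set $\Pi$, let $\cB(\Pi,w)$ be the event that there are a set $T$ and a union $\gamma$ of clusters of $D(\sigma)$ such that
\begin{itemize}
\item $|T|\le50w/d$, and every $80$-component of $T\cup\Pi$ meets $\Pi$;
\item every vertex of $\gamma$ is within distance $38$ of $T$, and $t(\gamma)\ge2w$.
\end{itemize}

\begin{cor}\label{cor:cluster}
For the uniform coloring of $\T$, and for any Gibbs measure on $\Z^d$,
\[\PP(\cB(\Pi,w))\le\exp[O(|\Pi|\log d)-w/(3q)]\qquad\forall w\ge d/50.\]
\end{cor}

\begin{proof}
By Proposition \ref{prop:count}(c), it is enough to show that for a given $T$ a suitable $\gamma$ exists with probability at most $2e^{-w/(2q)}$. Let $S$ be the set of vertices within distance $39$ of $T$, so $|S|\le d^{50}w$.

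Consider the torus first. For each $\sigma$ admitting a suitable $\gamma$, fix one. Let $\omega$ be any coloring of $\T$ without defects, and exchange $\sigma$ and $\omega$ on $N[\gamma]$ to obtain $\sigma'$ and $\omega'$. These are proper, since no edge leaving $N[\gamma]$ contains a defect of $\sigma$. Moreover $D(\omega')=\gamma$, so the map $(\sigma,\omega)\mapsto(\sigma',\omega')$ is injective.

For the coloring $\omega'$ we have $F_c=G_c(\gamma)$ when $Y$ is odd and $c\notin A$, and also when $Y$ is even and $c\in A$. So $\omega'\in\cG(S,Y,w)$ for one of the two classes $Y$. By Lemma \ref{main lemma} there are at most $2\kappa^{n/2}e^{-w/(2q)}$ possible $\omega'$, while there are $\kappa^{n/2}$ possible $\omega$. This gives the bound.

For a Gibbs measure, condition on the colors outside $S$, identify a box containing a neighborhood of $S$ with part of a large torus, and use the same injection.
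\end{proof}

\section{Proof of Theorem \ref{MT}}\label{sec:MT}

We first show that a sample from a maximal measure singles out one balanced set. This is done on a coarse copy of $\Z^d$, whose elements we call \textit{sites}; the site $z$ represents the box $R_{\ell z}$.

\bigskip

\nin\textit{Notation.}
\begin{itemize}
\item For balanced $A$, a vertex $x$ is \textit{$A$-good} if $\sigma(N(u))=A$ for at least $(1/2-d^{-2})\ell^d$ odd vertices $u\in x+\{1,\dots,\ell-1\}^d$. It is \textit{bad} if it is not $A$-good for any balanced $A$.
\item A site $z$ is \textit{closed} if $\ell z+ie_j$ is bad for some $0\le i\le\ell$ and $j\in[d]$. Otherwise $z$ is \textit{open}, and its \textit{label} is the set $A$ for which $\ell z$ is $A$-good.
\item An \textit{island} is a maximal $*$-connected set of closed sites, and its \textit{hull} is the smallest box containing it. A site is \textit{free} if it lies in no hull.
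\item A finite $*$-connected set $Z$ of sites is \textit{crowded} if at least $|Z|/\ell^{2d}$ of its sites are not free.
\item $\zeta=\exp[-\ell^{d/2}]$.
\end{itemize}
If $x$ is $A$-good and $x'\in N[x]$ is $A'$-good, then the two sets of witnesses $u$ are too large to be disjoint, so $A=A'$. Thus labels are well defined, and adjacent open sites have the same label.

\begin{lem}\label{lem:closed}
If $\mu$ is maximal and $Z$ is a finite set of sites, then
\[\mu(\mbox{all sites of $Z$ are closed})\le\zeta^{|Z|}.\]
\end{lem}

\begin{proof}
Fix a coset $\mathbb L$ of $\ell\Z^d$, let $\ell$ divide $m$, and consider a coloring of $\T$. We use Section \ref{sec:ml} with $S=\T$ and $Y$ odd, so that $L_u=\sigma(N(u))$ for all $u\in Y$.

Suppose $x$ is bad, and let $b$ count the pairs of odd vertices of $R_x$ at distance $2$ with different lists. Only $d\ell^{d-1}=\ell^d/(2d^2)$ vertices of $R_x$ can lie outside $x+\{1,\dots,\ell-1\}^d$. So by Proposition \ref{prop:isop}, either $\ell b\ge\ell^d/(2d^2)$, or at least $\ell^d/4$ odd vertices of $R_x$ share a list that is not balanced. In either case,
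\[\frac b{4d^2}+\frac1q|\{u\in Y\cap R_x:L_u\mbox{ is not balanced}\}|\ge\ell^d/d^8.\]
Hence $\tau_Y\ge n/d^8$ if all of $\mathbb L$ is bad. By Lemma \ref{main lemma}, this has probability at most $\exp[-n/d^9]$ for a uniform coloring. Reflections through vertices preserve parity, so Proposition \ref{prop:chess} applies: any $k$ given points of $\mathbb L$ are all bad with probability at most $\zeta_0^k$, where $\zeta_0=\exp[-\ell^d/d^9]$.

We claim that the same bound holds for $\mu$. Let $K\sub\mathbb L$ have size $k$. Take $J$ disjoint translates of $K$, by vectors of $\ell\Z^d$ that preserve $\mu$, whose blocks lie in $\Lambda$; we can keep $J/n$ bounded away from $0$ as $m\to\infty$. Let $Q$ be the number of these translates that are entirely bad. For the uniform coloring, expanding the product gives $\E(1+s)^Q\le(1+s\zeta_0^k)^J$ for all $s>0$. So $\{Q\ge(\zeta_0^k+\eta)J\}$ is negligible for each $\eta>0$. Under $\mu^{(m)}$ the mean of $Q/J$ is $\mu(\mbox{all of $K$ is bad})$, and the claim follows from Lemma \ref{lem:transfer}.

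Finally, each closed site $z$ has a bad vertex at one of $d\ell+1$ offsets from $\ell z$. Specifying the offsets for $z\in Z$ and applying the claim to the most frequent one, we bound the probability in the lemma by $[(d\ell+1)\zeta_0^{1/(d\ell+1)}]^{|Z|}\le\zeta^{|Z|}$.
\end{proof}

\begin{lem}\label{lem:crowded}
Under a maximal measure, a.s.\ all islands are finite. A given site lies in a crowded set with probability at most $e^{-2d}$, and a.s.\ lies in only finitely many crowded sets.
\end{lem}

\begin{proof}
The first assertion follows from Lemma \ref{lem:closed} and Proposition \ref{prop:count}(b). Say an island $I$ has \textit{class} $j\geq 1$ if $2^{j-1}\le|I|<2^j$; its hull then has sides shorter than $2^j$.

Let $Z\ni x_0$ be crowded. For some $j$, the hulls of class $j$ cover at least $2^{-j}|Z|/\ell^{2d}$ sites of $Z$. If $k$ $(\ge1)$ is the number of islands of class $j$ whose hulls meet $Z$, then
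\begin{equation}\label{Zsize}
|Z|\le k\ell^{2d}2^{j(d+1)}.
\end{equation}
Walk around a spanning tree of $Z$ from $x_0$, list these islands in the order in which their hulls are reached, and pick a site $x_i$ in the $i$th island. Then
\[\sum_{i=1}^k\|x_i-x_{i-1}\|_\infty\le2|Z|+2k2^j\le kB,\qquad\mbox{where }B=4\ell^{2d}2^{j(d+1)}.\]
The number of sequences satisfying this bound is at most $2^{dk}\binom{dk(B+1)}{dk}\le(2e(B+1))^{dk}$. Also, the $x_i$'s lie in disjoint $*$-connected sets of $2^{j-1}$ closed sites each. So the probability that a given pair $(j,k)$ arises from some crowded $Z\ni x_0$ is at most
\[\Big[(2e(B+1))^d(e3^d\zeta)^{2^{j-1}}\Big]^k\le\zeta^{k2^{j-2}}.\]
These bounds sum to less than $e^{-2d}$. By Borel--Cantelli, a.s.\ only finitely many pairs arise, and then \eqref{Zsize} bounds $|Z|$.
\end{proof}

In particular, free sites exist a.s. No island separates two free sites, since the complement of its hull is connected. By Proposition \ref{prop:sep}, any two free sites are therefore joined by a path of open sites, and so have the same label. Call this label the \textit{phase} of $\sigma$.

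The phase is invariant under $\ell\Z^d$. Conditioning a periodic Gibbs measure on such an invariant event gives a periodic Gibbs measure, and entropy is affine (see \cite[Chapters 14 and 15]{Geo}). Hence
\begin{equation}\label{mixture}
\mbox{each maximal measure is a mixture of maximal measures of constant phase.}
\end{equation}

Fix a balanced $A$. Let $\sigma^1,\sigma^2$ be independent samples from maximal measures $\mu_1,\mu_2$ of phase $A$, and put $D=D(\sigma^1)\cup D(\sigma^2)$. What remains is essentially the following statement:
\begin{equation}\label{main task}
\mbox{a.s.\ all clusters of $D$ are finite, and $\PP(v\in D)\le e^{-d/(200q)}$ for all $v$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{MT}, given \eqref{main task}]
We use the swapping argument of van den Berg \cite{vdB}. Let $F$ be a finite box, and let $W$ be the connected component of $F\cup N[D]$ containing $F$. By \eqref{main task}, $W$ is finite. No edge leaving $W$ meets $D$, so exchanging $\sigma^1$ and $\sigma^2$ on $W$ produces two proper colorings, with the same $D$ and $W$. By the Gibbs property, applied to each possible value of $W$, this involution preserves $\mu_1\times\mu_2$.

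It follows that $\mu_1$ and $\mu_2$ agree on $F$, so $\mu_1=\mu_2$. The exchange does not affect tail events, so it also gives $\mu_1(E\cap E')=\mu_1(E)\mu_1(E')$ whenever $E$ depends only on $F$ and $E'$ is a tail event. Thus there is at most one maximal measure of phase $A$. If it exists, we call it $\mu_A$; it is tail trivial (that is, extremal) and satisfies \eqref{eq.MT}. By \eqref{mixture}, every maximal measure is a mixture of the $\mu_A$'s that exist.

Next, no Gibbs measure satisfies \eqref{eq.MT} for two different sets $A,A'$. Otherwise a color $c\in A\triangle A'$ has probability at most $e^{-d/(200q)}\le d^{-2}$ at every vertex. Then $c\notin\sigma(N(v))$ with probability at least $1/2$, so $\sigma_v=c$ with probability at least $1/(2q)$, a contradiction.

A maximal measure exists, by the variational principle and the Lanford--Ruelle theorem (see \cite{Rue}), so some $\mu_A$ exists. An automorphism of $\Z^d$ or a permutation of $[q]$ maps it to an extremal maximal measure, hence to some $\mu_{A'}$, and \eqref{eq.MT} identifies $A'$. Namely, parity-preserving automorphisms fix $A$, the other automorphisms replace it by $[q]\setminus A$, and permutations act in the obvious way. These operations reach every balanced set, which completes the proof.
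\end{proof}

We now turn to \eqref{main task}. For finite $U\sub D$, let $\gamma^i=U\cap D(\sigma^i)$, colored by $\sigma^i$, and put
\[g(U)=g(\gamma^1)+g(\gamma^2),\qquad t(U)=t(\gamma^1)+t(\gamma^2).\]
Both are additive over the clusters of $U$, and $|U|\le|N(U)|\le g(U)\le4d|U|$. Say $U$ is \textit{thick} if it is $4$-linked and $t(U)<d^{-6}g(U)$. Thick sets will be handled by Lemma \ref{lem:crowded}, and the others by Corollary \ref{cor:cluster}.

\begin{lem}\label{lem:thick}
A given vertex lies in a thick set with probability at most $e^{-d}$, and a.s.\ lies in only finitely many thick sets.
\end{lem}

\begin{proof}
Suppose $z$ is free for $\sigma^i$, so $\ell z$ is $A$-good. An odd $u$ with $\sigma^i(N(u))=A$ has no defect in $N[u]$. Hence
\[|N(D(\sigma^i))\cap R_{\ell z}|\le(2d+1)d^{-2}\ell^d+2d\ell^{d-1}<\ell^d/4.\]
So each $G_c(\gamma^i)$ occupies less than half of its parity class in $R_{\ell z}$. By Proposition \ref{prop:isop}, $|G_c(\gamma^i)\cap R_{\ell z}|$ is at most $\ell$ times the number of pairs at distance $2$ in $R_{\ell z}$ with exactly one member in $G_c(\gamma^i)$.

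Now let $U$ be thick, and let $Z$ be the set of sites whose boxes meet $N[U]$. This set is $*$-connected, and $|U|/\ell^d\le|Z|\le2g(U)$. If $k_i$ of its sites are not free for $\sigma^i$, then summing over boxes and colors gives
\[g(U)\le4d^2\ell\,t(U)+q\ell^d(k_1+k_2)\le g(U)/2+q\ell^d(k_1+k_2).\]
So some $k_i$ is at least $|Z|/(8q\ell^d)$, and $Z$ is crowded for $\sigma^i$. Lemma \ref{lem:crowded} gives both assertions.
\end{proof}

The next lemma is deterministic, and holds equally for two colorings of $\T$.

\begin{lem}\label{lem:net}
Let $U\ne\emptyset$ be a finite set that is a union of clusters of $D$, each meeting $\Pi$, and suppose $t(U)\ge d^{-7}g(U)$. Then $\sigma^1$ or $\sigma^2$ lies in $\cB(\Pi,w)$ for some integer $w\ge\max\{t(U)/5,\,d/50\}$.
\end{lem}

\begin{proof}
Write $t=t(U)$, and let $T$ be a maximal subset of $U$ with pairwise distances greater than $38$. Each vertex of $U$ is within distance $38$ of $T$, so every $80$-component of $T\cup\Pi$ meets $\Pi$. We claim that $|T|\le10t/d$.

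For $v\in T$, choose $i$ with $v\in\gamma^i$, and let $G=G_c(\gamma^i)$ with $c=\sigma^i_v$; thus $N(v)\sub G$. The balls of radius $19$ about the points of $T$ are disjoint. So the number of $v$'s whose ball contains at least $d^8$ points of the corresponding $G$ is at most $g(U)/d^8\le t/d$. For any other $v$, Proposition \ref{prop:walk} gives $P^{18}\one_G\le d^8(9/d)^9\le1/2$ on $N(v)$. Then $N(v)$ contributes at least $d$ to
\[\sum_{u\in G}(1-P^{18}\one_G(u))\le9\cE(G).\]
Summing over $i$ and $c$, we find that there are at most $9t/d$ such $v$'s, and the claim follows.

In particular $t\ge d/10$. So $w=\lfloor t/4\rfloor$ satisfies $w\ge t/5\ge d/50$ and $|T|\le50w/d$. Each $\gamma^i$ is a union of clusters of $D(\sigma^i)$, and one of them has $t(\gamma^i)\ge2w$.
\end{proof}

\begin{proof}[Proof of \eqref{main task}]
Let $K$ be the union of the infinite clusters of $D$, and suppose $\PP(K\ne\emptyset)>0$. By periodicity, $\E|K\cap\Lambda|=(\eta+o(1))m^d$ for some $\eta>0$. Put $\Phi(U)=t(U)-d^{-7}g(U)$.

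A vertex of $K\cap\Lambda$ at distance more than $4s$ from the boundary of $\Lambda$ lies in a cluster of $K\cap\Lambda$ of size at least $s$. So by Lemma \ref{lem:thick} and periodicity, the thick clusters of $K\cap\Lambda$ have expected total size $o(m^d)$. Every cluster $U$ has $\Phi(U)\ge-|U|$, and those that are not thick have $\Phi(U)\ge d^{-7}|U|$. Therefore
\begin{equation}\label{Phi}
\E\,\Phi(K\cap\Lambda)\ge(\eta d^{-7}-o(1))m^d.
\end{equation}

Now sample two colorings of $\T$ independently from $\mu_1^{(m)}$ and $\mu_2^{(m)}$. Let $\Pi$ be the set of vertices within distance $4$ of the hyperplanes $x_i\in\{0,m\}$, so $|\Pi|=o(n)$. Let $U$ be the union of those clusters of the combined defect set that meet $\Pi$.

In each copy of $\Lambda$, the two colorings are distributed as $(\sigma^1,\sigma^2)|_\Lambda$, and $U$ consists of the defects that are $4$-linked to a defect in $\Pi$ within that copy. For $(\sigma^1,\sigma^2)$, this set contains $K\cap\Lambda$. Its other vertices lie in finite clusters of $D$ that come within distance $4$ of the boundary of $\Lambda$, so their expected number is $o(m^d)$. Since $\Phi$ is a sum over vertices of bounded terms, each determined by a ball of radius $2$, \eqref{Phi} implies
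\[\E\,\Phi(U)\ge(\eta d^{-7}-o(1))n.\]

As $\Phi(U)\le qn$, there is an $a>0$, independent of $m$, such that $\Phi(U)\ge an$ with probability at least $a$ for all large $m$. When this happens, Lemma \ref{lem:net} puts one of the two colorings in the union of the events $\cB(\Pi,w)$ over integers $w\ge an/5$. But this union is negligible by Corollary \ref{cor:cluster}, contradicting Lemma \ref{lem:transfer}. So $K=\emptyset$ a.s.

Finally, if $v\in D$, then its cluster is either thick or satisfies the hypotheses of Lemma \ref{lem:net} with $\Pi=\{v\}$. By Lemma \ref{lem:thick} and Corollary \ref{cor:cluster},
\[\PP(v\in D)\le e^{-d}+2\sum_{w\ge d/50}\exp[O(\log d)-w/(3q)]\le e^{-d/(200q)}.\qedhere\]
\end{proof}

\begin{remark}\label{rmk:sharp}
To see that \eqref{eq.MT} is sharp up to the constant in the exponent, let $|A|=\lceil q/2\rceil$, $c\in A$, and let $v$ be odd. With $\mu_A$-probability at least $1/2$ there is no defect within distance $2$ of $v$. Given this, the colors on $N(v)$ are independent and uniform in $A$. Hence
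\[\mu_A(\sigma_v=c)\ge\frac1q\,\mu_A\big(c\notin\sigma(N(v))\big)\ge\frac1{2q}\Big(1-\frac1{|A|}\Big)^{2d}\ge e^{-9d/q}.\]
\end{remark}

\end{document}
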